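# The least dimension of Fatou sets for solutions to PDE of $p$-Laplace type in domains with flat boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be the complement of a $k$-plane in $\mathbb R^n$, or a half space if $k=n-1$, and let $p>n-k$. We show that the least Hausdorff dimension of the Fatou set of a bounded $p$-harmonic function in $\Omega$ is attained, and equals the least dimension of a compact set of positive $p$-harmonic measure. For $p\ne2$ this number lies strictly between $0$ and $k$. The same holds for every operator $\mathcal A$ of $p$-Laplace type when $k\le n-2$, and in a half space for every odd $\mathcal A$ whose normal component is not linear. Without oddness, Fatou's theorem can hold in a half space with $p\neq 2$.

## 1. Introduction

Wolff [W] discovered that Fatou's theorem is false for the $p$-Laplace equation in a half plane when $p>2$, and Lewis [L] treated $1<p<2$. Akman, Lewis, and Vogel extended this to the disk [ALV1] and to complements of planes [ALV]. For flat boundaries the result is as follows.

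**Theorem 1.1** ([W], [L], [ALV]). *Let $\Omega=\mathbb R^n_+$, $k=n-1$, $1<p\neq2$, or let $\Omega=\mathbb R^n\setminus\mathbb R^k$, $k\le n-2$, $p>n-k$. Some bounded $p$-harmonic function in $\Omega$ has normal limits only on a set of $\mathcal H^k$ measure zero. Some bounded positive $p$-harmonic function has normal limit $0$ almost everywhere.*

For more general operators, [ALV] assumes that a Martin exponent is less than $k$, and verifies this near the $p$-Laplacian and in certain explicit cases.

In the other direction, Manfredi and Weitsman [MW] and Fabes, Garofalo, Marín-Malave, and Salsa [FGMS] proved in codimension one that Fatou sets have positive dimension. To my knowledge, no example with a Fatou set of dimension less than $k$ was known. On trees the gap was closed by Kaufman and Wu [KW] and by Kaufman, Llorente, and Wu [KLW]. Their results are the model for Theorems A and C below.

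### 1.1. Definitions and notation

Throughout, $1\le k\le n-1$ and $p>n-k$. Write $x=(x',x'')\in\mathbb R^k\times\mathbb R^{n-k}$ and $t=t(x)=|x''|$. Let $\Omega=\mathbb R^n\setminus\mathbb R^k$ if $k\le n-2$, and $\Omega=\mathbb R^n_+$ if $k=n-1$. Hausdorff measure, content and dimension are denoted by $\mathcal H^s$, $\mathcal H^s_\infty$ and $\dim$. Put $Q=[0,1]^k$. *Periodic* means $\mathbb Z^k$-periodic in $x'$.

**Definition 1.2.** As in [ALV], $\mathcal A\in M_p(\alpha)$ means that $\mathcal A:\mathbb R^n\to\mathbb R^n$ is $C^1$ off the origin, positively homogeneous of degree $p-1$, and
$$\langle D\mathcal A(\eta)\xi,\xi\rangle\ge\alpha^{-1}|\eta|^{p-2}|\xi|^2,\qquad |D\mathcal A(\eta)|\le\alpha|\eta|^{p-2}.$$
A *solution* is a continuous weak solution of $\nabla\cdot\mathcal A(\nabla u)=0$, in $\Omega$ unless stated otherwise.

If $u$ is a solution, then $-u$ is a solution for $\tilde{\mathcal A}(\eta)=-\mathcal A(-\eta)$, which is in the same class. We call $\mathcal A$ *odd* if $\tilde{\mathcal A}=\mathcal A$.

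**Definition 1.3.** A *normal curve* at $z\in\mathbb R^k$ is a curve in $\Omega\cap\{x'=z\}$ tending to $z$. Let $\mathcal F(u)$ be the set of $z$ at which $u$ has a limit along some normal curve. Let $\mathcal V(u)$ be the set of $z$ such that
$$\int_0^1\sup\{|\nabla u(x)|:\ t(x)=\tau,\ |x'-z|\le a\tau\}\,d\tau<\infty\quad\text{for every }a>0.$$

At points of $\mathcal V(u)$ there is a nontangential limit. So the usual Fatou sets lie between $\mathcal V(u)$ and $\mathcal F(u)$.

**Definition 1.4.** A compact set $K\subset\mathbb R^k$ is *null* if no bounded positive solution tends to $0$ at every point of $\mathbb R^k\setminus K$. (That is, $K$ has $\mathcal A$-harmonic measure zero.) Let $d$ be the infimum of the dimensions of compact sets which are not null. Let $\tilde d$ be the same number for $\tilde{\mathcal A}$, and put $d^*=\max(d,\tilde d)$.

**Theorem A.** *Let $\mathcal A\in M_p(\alpha)$. Then $d^*>0$, and the following hold.*

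*(a) Every bounded solution $u$ has $\dim\mathcal V(u)\ge d^*$.*

*(b) There are a solution $0\le\hat u\le1$ and a set $E$ with $\dim E=d^*$ such that $\liminf\hat u=0$ and $\limsup\hat u=1$ along every normal curve at every point of $\mathbb R^k\setminus E$. Thus $\dim\mathcal F(\hat u)=d^*$.*

*(c) There are a compact set $K$ with $\dim K=d$ and a bounded positive solution $\hat v$ which tends to $0$ at every point of $\mathbb R^k\setminus K$.*

A continuous periodic function $f$ on $\mathbb R^k$ is the boundary value of a unique bounded solution $Hf$. This solution has a constant limit $\mathcal E(f)$ as $t\to\infty$ (Lemma 2.3).

**Theorem B.** *We have $\mathcal E(f)=\int_Qf$ for all continuous periodic $f$ if and only if $k=n-1$, $p=2$, and the component $\mathcal A_n$ is linear.*

For the $p$-Laplacian this is due to [W], [L] and [ALV]. The main result is the next one.

**Theorem C.** *Let $\mathcal A\in M_p(\alpha)$. Suppose that either*

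*(i) $k\le n-2$, or*

*(ii) $k=n-1$, $\mathcal A$ is odd, and $\mathcal A_n$ is not linear (this last condition is automatic if $p\ne2$).*

*Then*
$$0<d=d^*=\min_u\dim\mathcal F(u)=\min_u\dim\mathcal V(u)<k,$$
*where $u$ ranges over bounded solutions. If $k=n-1$ and $\mathcal A_n$ is linear, then $d=d^*=k$.*

Thus both exceptional sets in Theorem 1.1 can be taken of dimension $d<k$. Moreover $\hat v$ vanishes continuously off a compact set of that dimension. For sets of measure zero and full $p$-harmonic measure, see [LMW]. For the Laplacian, Theorem A(a) recovers the theorems of Bourgain [B] and Havin and Mozolyako [HM] on finite normal variation, for bounded functions in a half space.

Oddness cannot be dropped from (ii).

**Theorem D.** *Let $k=n-1$, $0<|b|<1$, $q(\eta)=|\eta|+b\eta_n$, and $\mathcal A=\nabla(q^p/p)$. There is $\epsilon_0(b,n)>0$ such that, if $|p-2|<\epsilon_0$, then $\mathcal V(u)$ has full measure in $\mathbb R^k$ for every bounded solution $u$.*

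**Remark 1.5.** The first corollary in [ALV, §6.4] (arXiv version) asserts the failure of Fatou's theorem for these operators for all $p>2$ and $-1<b<0$. By Theorem D, its assertion about $\hat u$ cannot hold for $p$ near $2$. The gap series used there has coefficients of both signs, so it needs the negative of a solution to be a solution.

Section 2 contains the basic estimates. Sections 3–6 prove Theorems A–D in order.

## 2. Basic estimates for $\mathcal A$-harmonic functions

Constants $c\ge1$ depend only on $n,k,p,\alpha$, and all estimates apply to $\tilde{\mathcal A}$ as well. We have
$$\langle\mathcal A(\xi)-\mathcal A(\eta),\xi-\eta\rangle\ge c^{-1}(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\qquad|\mathcal A(\xi)|\le c|\xi|^{p-1}.\tag{2.1}$$

The following facts are standard and do not use oddness. See [S], [T], [HKM, Chapters 3 and 6], and [ALV, §§2 and 6.1].

**Lemma 2.1.** *(a) The comparison principle holds in bounded open sets. A finite maximum of solutions is a subsolution, and a finite minimum is a supersolution. Locally uniform limits of solutions are solutions.*

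*(b) Harnack's inequality and interior Hölder estimates for the gradient hold. In particular $r|\nabla u(x)|\le c\operatorname{osc}_{B(x,r)}u$.*

*(c) Points of $\mathbb R^k$ are regular for the Dirichlet problem. There is $\gamma\in(0,1/2)$ such that, if $z\in\mathbb R^k$ and a solution $v$ has $\limsup v\le0$ at each point of $\mathbb R^k\cap B(z,r)$, then*
$$v(x)\le c\,(|x-z|/r)^{2\gamma}\sup_{\Omega\cap B(z,r)}v_+,\qquad x\in\Omega\cap B(z,r).\tag{2.2}$$

For a bounded solution $v\in C(\bar\Omega)$ and $b\ge0$, it follows that
$$v(y)\le a+b|y-z|^\gamma\text{ on }\mathbb R^k\quad\Longrightarrow\quad v(x)\le a+cb|x-z|^\gamma\text{ in }\Omega.\tag{2.3}$$
Indeed, $M(r)=\sup_{B(z,r)}(v-a)_+$ satisfies $M(\vartheta r)\le br^\gamma+c\vartheta^{2\gamma}M(r)$. Choose $c\vartheta^\gamma\le1/2$, take the supremum of $r^{-\gamma}M(r)$ over $r\ge r_0$, and let $r_0\to0$.

The next lemma replaces Wolff's energy estimate [W, Lemma 1.4]. The point is that $R$ does not depend on the regularity of $F$.

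**Lemma 2.2.** *For each $\epsilon\in(0,1)$ there is $R>1/\epsilon$ with the following property. Let $h\ge0$, and let $u,v$ be solutions with $u\le1$ and $v\ge0$ on $\{|x'|<R,\ h/2<t<R\}$. Suppose that a periodic function $F:\{t=h\}\to[0,1]$ satisfies $\limsup u\le F\le\liminf v$ at each point of $\{t=h,\ |x'|<R\}$. Then*
$$u\le v+\epsilon\quad\text{on }\{x'=0,\ h+\epsilon\le t\le1/\epsilon\}.$$

*Proof.* Let $\rho=R/6$ and $Z=\mathbb Z^k\cap B(0,\rho)$. On $\{|x'|<3\rho,\ h<t<3\rho\}$ put
$$U=\max\big(0,\max_{z\in Z}u(\cdot-z)\big),\qquad V=\min\big(1,\min_{z\in Z}v(\cdot-z)\big).$$
These are a subsolution and a supersolution with values in $[0,1]$. Harnack's inequality for $1-u$ and $v$, with the gradient estimate, gives $|\nabla U|+|\nabla V|\le c/t$. By periodicity of $F$, the function $w=(U-V-\epsilon/4)_+$ vanishes near $\{t=h\}$. Extend it by $0$ to $t\le h$.

Let $\zeta$ be a cutoff supported in $\{|x'|<2\rho,\ t<2\rho\}$, equal to $1$ on $\{|x'|\le\rho+1,\ t\le\rho\}$, with $|\nabla\zeta|\le c/\rho$. Put $m=\max(p,2)$ and $\sigma=mp$. Where $w>0$, (2.1) gives
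$$\langle\mathcal A(\nabla U)-\mathcal A(\nabla V),\nabla w\rangle\ge c^{-1}t^{m-p}|\nabla w|^m.$$
Testing with $\zeta^\sigma w^{\sigma-m+1}$, we get
$$\int\zeta^\sigma w^{\sigma-m}|\nabla w|^mt^{m-p}\le c\int(\zeta w)^{\sigma-m}t^{-p}\,(t/\rho).$$
Since $p>n-k$, Hardy's inequality on rays in $x''$ gives $\int|g|^mt^{-p}\le c\int|\nabla g|^mt^{m-p}$ for $g$ vanishing near $\mathbb R^k$. Take $g=(\zeta w)^p$ and use Hölder's inequality:
$$I:=\int(\zeta w)^\sigma t^{-p}\le c\int(\zeta w)^{\sigma-m}t^{-p}(t/\rho)\le c\,I^{1-1/p}\rho^{(n-p)/p}.$$
Thus $I\le c\rho^{n-p}$.

If the conclusion fails at a point $X$, then $w\ge\epsilon/2$ on the balls $B(X+z,\epsilon^2/c)$, $z\in Z$. So $I\ge\rho^k/c(\epsilon)$. Since $n-p<k$, this is impossible for large $R$. ∎

**Lemma 2.3.** *For continuous periodic $f$ there is a unique bounded solution $Hf\in C(\bar\Omega)$ with boundary values $f$, and it is periodic.*

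*(a) If a bounded solution $v$ has $\limsup v\le f$ on $\mathbb R^k$, then $v\le Hf$. If $Hf\le Hg$ on $\{t=h\}$, the same holds on $\{t\ge h\}$.*

*(b) There is a constant $\mathcal E(f)$ with $|Hf-\mathcal E(f)|\le c\,t^{-1/c}\|f\|_\infty$. If $f\ge0$, then $Hf\approx\mathcal E(f)$ on $\{t=1\}$.*

*Proof.* Existence follows by exhaustion and Lemma 2.1. After a translation and an affine normalization, Lemma 2.2 with $\epsilon\to0$ gives (a) and uniqueness. Uniqueness gives periodicity.

By (a), the extreme values of $Hf$ on $\{t\ge h\}$ occur on $\{t=h\}$. For $h\ge1/2$, any two points of $\{t=2h\}$ are joined, modulo $\mathbb Z^k$, by a Harnack chain of bounded length in $\{t>h\}$. So the oscillation decreases by a fixed factor when $h$ is doubled, and (b) follows. ∎

Both $H$ and $\mathcal E$ are monotone, positively homogeneous, and commute with the addition of constants. Let $\mathcal P$ be the class of periodic Lipschitz functions, and let $[\,\cdot\,]_\gamma$ be the Hölder seminorm. The next lemma is a uniform version of [W, Lemma 1.6].

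**Lemma 2.4.** *For each $\epsilon>0$ there are $T,\delta>0$ with the following property. If $N\in\mathbb N$, $a,b,\phi\in\mathcal P$, $0\le b\le1$, $|\phi|\le1$, and $[a]_\gamma+[b]_\gamma\le\delta N^\gamma$, then*
$$\big|H\big(a+b\,\phi(N\cdot)\big)-H\big(a+b\,\mathcal E(\phi)\big)\big|\le\epsilon\quad\text{on }\{t\ge T/N\}.$$

*Proof.* Choose $T\ge1$ so that $|H\phi-\mathcal E(\phi)|\le\epsilon/4$ on $\{t=T\}$ for all such $\phi$. Fix $z\in\mathbb R^k$ and put
$$v(x)=H(a+b\phi(N\cdot))(z+x/N)-a(z).$$
Its boundary values differ from $b(z)\phi(Nz+y)$ by at most $\delta|y|^\gamma$. By (2.3), $|v|\le1+c\delta|x|^\gamma$.

Choose $R$ large and then $\delta$ small. Lemma 2.2, applied in both directions, gives $|v-b(z)H\phi(Nz+\cdot)|\le\epsilon/4$ on $\{x'=0,\ t=T\}$. Also, by (2.3), $H(a+b\mathcal E(\phi))$ is within $c\delta T^\gamma\le\epsilon/4$ of $a(z)+b(z)\mathcal E(\phi)$ on $\{x'=z,\ t=T/N\}$. This proves the inequality on $\{t=T/N\}$, and Lemma 2.3(a) extends it. ∎

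## 3. Proof of Theorem A

### 3.1. A zero-one law

Let $\mathcal P_1=\{f\in\mathcal P:0\le f\le1\}$ and $|f|_s=\mathcal H^s_\infty(Q\cap\operatorname{supp}f)$. Define
$$\mu(s)=\lim_{\delta\to0}\ \sup\{\mathcal E(f):f\in\mathcal P_1,\ |f|_s<\delta\},\qquad d_0=\inf\{s>0:\mu(s)>0\}.$$
The function $\mu$ is nondecreasing and equals $1$ for $s>k$. Note that $|\phi(N\cdot)|_s\le N^k|\phi|_s$.

**Lemma 3.1.** *If $s>d_0$, then $\mu(s)=1$. Moreover, given $f\in\mathcal P_1$ and $\epsilon>0$, there is $g\in\mathcal P_1$ with $g\le f$, $|g|_s<\epsilon$, and $|Hg-Hf|\le\epsilon$ on $\{t\ge\epsilon\}$.*

*Proof.* Write $\mu=\mu(s)>0$ and fix $\delta,\epsilon>0$. Choose $f_0\in\mathcal P_1$ with $|f_0|_s<\delta$ and $\mathcal E(f_0)>\mu-\epsilon$. Choose $N$ so that Lemma 2.4 applies to $a=f_0$, $b=1-f_0$. Then choose $\phi\in\mathcal P_1$ with $|\phi(N\cdot)|_s<\delta$ and $\mathcal E(\phi)>\mu-\epsilon$.

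The function $f_1=f_0+(1-f_0)\phi(N\cdot)$ has $|f_1|_s<2\delta$ and
$$1-\mathcal E(f_1)\le(1-\mathcal E(f_0))(1-\mathcal E(\phi))+\epsilon.$$
Hence $1-\mu\le(1-\mu)^2$, and $\mu=1$.

For the second assertion take $g=f\phi(N\cdot)$. First choose $N$ by Lemma 2.4 with $a=0$, $b=f$. Then choose $\phi$ with $\mathcal E(\phi)$ close to $1$ and $N^k|\phi|_s<\epsilon$. ∎

### 3.2. Construction of examples

*Proof of (c), and of $d_0=d$.* Starting from $f_0=1$, use Lemma 3.1 to get a decreasing sequence $f_j\in\mathcal P_1$ with $|f_j|_{d_0+1/j}<2^{-j}$ and $Hf_j(e_n)\ge1/2$. Let $\chi$ be a cutoff equal to $1$ on $B(0,R)$, where $R$ corresponds to $\epsilon=1/4$ in Lemma 2.2. Let $0\le v_j\le1$ be a solution with boundary values $\chi f_j$. Lemma 2.2 gives $v_j(e_n)\ge1/4$, so a subsequence converges to a positive solution $\hat v$.

The compact set $K=\operatorname{supp}\chi\cap\bigcap_j\operatorname{supp}f_j$ has dimension at most $d_0$. Near any other point of $\mathbb R^k$, $\chi f_j$ vanishes for all large $j$. By (2.2), $\hat v$ tends to $0$ there. Thus $d\le\dim K\le d_0$.

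Conversely, let $K'$ be compact with $\dim K'<s<d_0$. There are $f\in\mathcal P_1$, equal to $1$ on $K'$, with $|f|_s$ arbitrarily small. A solution $0\le v\le1$ tending to $0$ off $K'$ satisfies $v(e_n)\le Hf(e_n)\le c\mathcal E(f)$. Since $\mu(s)=0$, we get $v=0$. So $d=d_0=\dim K$. ∎

*Construction for (b).* Let $f_1=1/2$. Given $f_j\in\mathcal P_1$, choose $h_j\le2^{-j}$, smaller than the previous heights, so that $|Hf_j(x)-f_j(x')|\le2^{-j}$ on $\{t=h_j\}$.

If $j$ is odd, apply Lemma 3.1 to $\mathcal A$ and $f_j$. If $j$ is even, apply it to $\tilde{\mathcal A}$ and $1-f_j$. We obtain $f_{j+1}\in\mathcal P_1$ with
$$|Hf_{j+1}-Hf_j|\le2^{-j}\text{ on }\{t\ge h_j\},\qquad\mathcal H_\infty^{d^*+1/j}(Q\cap E_j)<2^{-j}.$$
Here $E_j=\operatorname{supp}f_{j+1}$ for odd $j$, and $E_j=\operatorname{supp}(1-f_{j+1})$ for even $j$.

The solution $\hat u=\lim Hf_j$ satisfies $|\hat u(x)-f_j(x')|\le3\cdot2^{-j}$ on $\{t=h_j\}$. The set $E=\limsup E_j$ has dimension at most $d^*$. If $z\notin E$, then $f_j(z)$ eventually alternates between $0$ and $1$. Every normal curve at $z$ meets $\{t=h_j\}$ for all large $j$. So (b) will follow from (a).

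### 3.3. Points where a solution does not decrease much

By (2.2), fix $c_0$ so that $Hf\ge1/2$ on $B(y,2r)$ whenever $f\in\mathcal P_1$ equals $1$ on $B(y,c_0r/2)$. Let $\Gamma(M,N)$ be the supremum of $\mathcal E(f)$ over those $f\in\mathcal P_1$ which are supported in the integer translates of $M$ balls of radius $c_0/N$.

**Lemma 3.2.** *As $N\to\infty$, $\Gamma(M,N)\to0$ if $MN^{-s}\to0$ for some $s<d$, and also if $M$ is fixed.*

*Proof.* The first statement follows from $\mu(s)=0$. If the second fails, a limiting argument gives a bounded positive solution $v$ which tends to $0$ off a discrete set $S\subset\mathbb R^k$. Let $m=\sup v$.

On a small sphere about a point of $S$, (2.2) gives $v\le m/2$ near $\mathbb R^k$. Harnack's inequality for $m-v$ then gives $v\le\vartheta m$ on the whole sphere, with $\vartheta<1$ independent of the radius. Lemma 2.3(a) yields $v\le\vartheta m$, a contradiction. ∎

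**Lemma 3.3.** *For each $\epsilon\in(0,1)$ there are $R>1$ and $\Gamma_0>0$ with the following property. Let $N\ge2$, $\Gamma(M,N)<\Gamma_0$, $X\in\Omega$, $\tau=t(X)$, and $\theta>0$. Suppose that a solution $u$ satisfies*
$$u\le u(X)+\theta\quad\text{on }\{|x'-X'|<R\tau,\ \tau/(2N)<t<R\tau\}.$$
*Then there are $M$ points $Y_i$ with*
$$t(Y_i)=\tau/N,\quad|Y_i'-X'|<R\tau,\quad|Y_i'-Y_j'|\ge\tau/N\ \ (i\ne j),\quad u(Y_i)\ge u(X)-\epsilon\theta.$$

*Proof.* Assume $X'=0$ and $\tau=1$. Take $R$ from Lemma 2.2 for $\epsilon/4$. Put $U=(u-u(X)+\epsilon\theta)/(2\theta)$, so that $U\le1$ in the box.

Suppose a maximal family of points $Y_i$ as in the statement has fewer than $M$ members. Take $f$ as in the definition of $\Gamma(M,N)$, equal to $1$ on the balls $B(Y_i',c_0/(2N))$. By maximality, $U\le\min(1,2Hf)$ on $\{t=1/N,\ |x'|<R\}$. Lemmas 2.2 and 2.3 give
$$\epsilon/2=U(X)\le2Hf(X)+\epsilon/4\le c\Gamma_0+\epsilon/4.$$
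This is false for small $\Gamma_0$. ∎

### 3.4. The lower bound

Fix $\kappa\in(0,1/2]$. Let $R,\Gamma_0$ be given by Lemma 3.3 for $\epsilon=10^{-4}\kappa$.

**Proposition 3.4.** *There is $c_2=c_2(k)$ with the following property. Let $0<s\le k$, let $N\ge\max(2^{10},16R)$ be a power of $2$, and suppose that*
$$\Gamma(M,N)<\Gamma_0,\qquad M\ge c_2R^kN^{s(1+2\kappa)}.\tag{3.1}$$
*Then $\mathcal H^s(\mathcal V(u))>0$ for every bounded solution $u$.*

This finishes the proof of Theorem A. Indeed, if $0<s<d$, choose $\kappa$ with $s(1+2\kappa)<d$. By Lemma 3.2, (3.1) can be satisfied for large $N$. So $\dim\mathcal V(u)\ge d$, and the same argument for $-u$ gives $\dim\mathcal V(u)\ge\tilde d$.

To see that $d^*>0$, take $\kappa=1/2$ and $M\ge2c_2R^k$. Choose $N$ large by Lemma 3.2, and then $s>0$ with $N^{2s}\le2$. The proposition applied to $\hat u$ gives $d^*\ge s$.

*Proof of Proposition 3.4.* Suppose that $\mathcal H^s(\mathcal V(u))=0$. There are balls $B(z_i,a_i)\subset\mathbb R^k$ with $\sum a_i^s<\infty$ which cover each point of $\mathcal V(u)$ infinitely often. The finite measure $\nu=\sum a_i^s\delta_{z_i}$ satisfies
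$$\limsup_{r\to0}r^{-s}\nu(B(z,r))>0\quad\text{for every }z\in\mathcal V(u).\tag{3.2}$$
We construct a point of $\mathcal V(u)$ at which (3.2) fails.

For $X\in\Omega$, let $\ell=\ell(X)$ be the power of $2$ in $[t(X),2t(X))$. Put
$$W_X(Y)=\exp\frac{|Y-X|}{R\ell},\qquad\Phi(X)=\ell^{-s}\int\Big(1+\frac{|y-X'|}{R\ell}\Big)^{-k-1}d\nu(y).$$
Call $(X,\theta)$, $\theta>0$, *admissible* if $u\le u(X)+50\theta W_X$ on $\{t\ge t(X)\}$. Any pair with $\theta>\operatorname{osc}u$ is admissible.

**Step 1: the successor of an admissible pair.** Set
$$\beta=\max\Big(\theta,\ \sup\Big\{\frac{u(Y)-u(X)}{W_X(Y)}:\ \frac{t(X)}{2N}\le t(Y)\le t(X)\Big\}\Big).$$
Then
$$u\le u(X)+50\beta W_X\quad\text{on }\{t\ge t(X)/(2N)\}.\tag{3.3}$$
We define $(X^+,\theta^+)$ in two cases. In both, write
$$r=\frac{|X^+-X|}{R\ell},\qquad G(Y)=\exp\frac{|Y-X^+|}{R\ell},$$
so that $W_X\le e^rG$.

*Climbing, when $\beta>\theta$.* Let $X^+$ attain the supremum, and put $\theta^+=2(u(X^+)-u(X))=2\beta e^r$. By (3.3), $u\le u(X^+)+25\theta^+G$ on $\{t\ge t(X)/(2N)\}$. Since $G\le W_{X^+}$, the new pair is admissible.

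*Branching, when $\beta=\theta$.* By (3.3), Lemma 3.3 applies with $50e^3\theta$ in place of $\theta$. It gives $M$ points with $u(Y_i)\ge u(X)-\kappa\theta/8$. Let $X^+$ be one with the least $\Phi(Y_i)$, and put $\theta^+=(1-\kappa)\theta\ge\theta/2$. Here $r\le3$ and $W_{X^+}=G^N$.

- If $t(X)/N\le t(Y)\le t(X)$, then $u(Y)-u(X^+)\le(e^3+1)\theta G(Y)$.
- If $t(Y)\ge t(X)$, then $u(Y)-u(X^+)\le(50e^3+1)\theta G(Y)$. Also $|Y-X^+|\ge\ell/4$, so $G(Y)^{N-1}\ge e^{15/4}$.

In either range the bound is at most $50\theta^+G(Y)^N$. So the new pair is admissible.

In both cases we have
$$u\le u(X^+)+c\theta^+G\quad\text{on }\{t\ge t(X)/(2N)\}.\tag{3.4}$$
Also, in both cases $u(X)-\theta/4$ increases by at least $\kappa\beta/8$.

Iterate from an admissible pair, and denote the resulting quantities by $X_j,\theta_j,\beta_j,\ell_j,r_j$. Since $u$ is bounded, $\sum\beta_j<\infty$. Since $\beta_{j+1}\ge\theta_{j+1}$, we have
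$$\beta_{j+1}\ge2e^{r_j}\beta_j\ \text{ (climbing)},\qquad\beta_{j+1}\ge(1-\kappa)\beta_j,\ \ r_j\le3\ \text{ (branching)}.\tag{3.5}$$
So there are infinitely many branching steps, and $\ell_j\to0$. Always $\ell_j/(2N)\le\ell_{j+1}\le\ell_j$.

**Step 2: convergence of $X_j$.** Let $J=\{j:\ell_{j+1}<\ell_j\}$. For $j\in J$ and $m\ge1$, let $i(j,m)$ be the first index $i$ with $\ell_i<2^{-m}\ell_j$. Put
$$\Sigma_m=\sum_{j<i<i(j,m)}r_i.$$
At most $1+m/10$ of the steps in this sum are branching steps, because $N\ge2^{10}$. By (3.5),
$$\beta_{j+1}e^{\Sigma_m}\le(2e^3)^{1+m/10}\beta_{i(j,m)}\le c(3/2)^m\beta_{i(j,m)}.$$
Moreover,
$$\sum_{i>j}|X_{i+1}-X_i|=\tfrac12R\ell_j\sum_{m\ge1}2^{-m}\Sigma_m.$$
Hence $X_j$ converges to some $z\in\mathbb R^k$. With $\rho_j=|z-X_{j+1}|/(R\ell_j)$, Jensen's inequality gives
$$\beta_{j+1}e^{2\rho_j}\le\Theta_j:=c\sum_{m\ge1}(3/4)^m\beta_{i(j,m)}.\tag{3.6}$$

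The numbers $\ell_j$, $j\in J$, are distinct powers of $2$. If $i(j,m)=i$, then $\ell_i<2^{-m}\ell_j\le2N\ell_i$. So for fixed $m$ the map $j\mapsto i(j,m)$ is at most $\log_2(2N)$ to one. Consequently $\sum_{j\in J}\Theta_j<\infty$.

**Step 3: $z\in\mathcal V(u)$.** Fix an aperture $a$. Below, $C$ is any constant independent of $j$. Let $j\in J$, and let $X^*$ be the point at height $\ell_j$ on the normal ray through $X_{j+1}$. By (3.3) at $X_{j+1}$ and Harnack's inequality,
$$u(X^*)\ge u(X_{j+1})-C\beta_{j+1}.$$
By (3.4), the function $w=u(X_{j+1})+C\beta_{j+1}e^{3\rho_j/2}-u$ is nonnegative on
$$\{|x-X_{j+1}|<(\tfrac32R\rho_j+C)\ell_j,\ t>\ell_j/2\}.$$

Let $\ell_j\le t(Y)\le8N\ell_j$ and $|Y'-z|\le a\,t(Y)$. We can join $X^*$ to $Y$ within this set by a Harnack chain of at most $C\log(2+\rho_j)$ balls: rise to height $(1+R\rho_j/10)\ell_j$, move across, and descend. Therefore
$$|u(Y)-u(X_{j+1})|\le C\beta_{j+1}e^{3\rho_j/2}(2+\rho_j)^C\le C\Theta_j.$$
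As $a$ is arbitrary, the gradient estimate gives $t|\nabla u|\le C\Theta_j$ in each cone at $z$ for $2\ell_j\le t\le4N\ell_j$. These intervals cover all small heights, and $\sum\Theta_j<\infty$. So $z\in\mathcal V(u)$.

**Step 4: (3.2) fails at $z$.** Put $b=k+1+s\log_2(2N)$. In a climbing step,
$$\Phi(X^+)\le(2N)^s(1+r)^{k+1}\Phi(X)\le(2e^r)^b\Phi(X).$$
In a branching step the $Y_i'$ are $\ell/(2N)$-separated in $B(X',R\ell)$. Considering $|y-X'|\le2R\ell$ and $|y-X'|>2R\ell$ separately, we find
$$\sum_i\Big(1+\frac{N|y-Y_i'|}{R\ell}\Big)^{-k-1}\le c_1(k)R^k\Big(1+\frac{|y-X'|}{R\ell}\Big)^{-k-1}.$$
Take $c_2=2^{2k+1}c_1$. Since $1-\kappa\ge4^{-\kappa}$, (3.1) gives
$$\Phi(X^+)\le c_1R^kN^sM^{-1}\Phi(X)\le(1-\kappa)^b\Phi(X).$$
By (3.5), $\Phi(X_j)/\beta_j^b$ is nonincreasing. For $j\in J$, (3.6) now gives
$$\ell_j^{-s}\nu(B(z,\ell_j))\le C(1+\rho_j)^{k+1}\Phi(X_{j+1})\le C(1+\rho_j)^{k+1}\beta_{j+1}\le C\Theta_j\to0.$$
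Consecutive radii have ratio at most $2N$, so this contradicts (3.2). ∎

## 4. Proof of Theorem B

### 4.1. The case $k\le n-2$

The idea is that a $k$-plane is invisible to a uniformly elliptic linear equation. Suppose that $\mathcal E(f)=\int_Qf$ for all $f$.

Let $\Delta=\mathbb R^k\cap B(0,1/4)$ and $K_0=\mathbb R^k\setminus(\Delta+\mathbb Z^k)$. Choose continuous periodic data $g\ge0$ on $K_0$, nonconstant on the relative boundary of $\Delta$. Let $u$ be the least nonnegative solution in $\mathbb R^n\setminus K_0$ with these boundary values.

It is the increasing limit of the solutions in $B(0,R)\setminus K_0$ with data $g\min(1,R-|x|)$ on $K_0$ and $0$ on the sphere. It is bounded, periodic by minimality, and continuous on $\mathbb R^n$ by Wiener's criterion, since $p>n-k$.

As $u$ is nonconstant on $\Delta$, there is a ball $B$ centered at some $z\in\Delta$ such that $\bar B\cap K_0=\emptyset$ and $\nabla u\ne0$ on $\bar B$. Choose a smaller concentric ball $B'=B(z,r)$ with
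$$m_0:=\max_{\bar B'}u<\sup_Bu.$$
Put $m_1=\sup u$ and $D=\mathbb R^k\cap\bar B(z,r/2)$.

Let $v_\epsilon$ be the least nonnegative solution off $K_0\cup(D+\mathbb Z^k)$ with values $u$ on $K_0$ and $u+\epsilon$ on $D+\mathbb Z^k$. Then $w_\epsilon=(v_\epsilon-u)/\epsilon$ takes values in $[0,1]$. Our assumption, applied to the traces of $u$ and $v_\epsilon$, gives
$$\lim_{t\to\infty}w_\epsilon=\int_Qw_\epsilon\,dx'\ge\int_Ddx'>0.\tag{4.1}$$

Let $c_\epsilon=\max_{\partial B'}w_\epsilon$. For $\epsilon<m_1-m_0$, the function
$$u+\epsilon c_\epsilon\min\Big(1,\frac{m_1-u}{m_1-m_0}\Big)$$
is a nonnegative minimum of two solutions. It dominates $v_\epsilon$ on $K_0$ and on $\partial B'+\mathbb Z^k$. Comparing it with the approximations of $v_\epsilon$, we get
$$w_\epsilon\le c_\epsilon\min\Big(1,\frac{m_1-u}{m_1-m_0}\Big)\quad\text{outside }B'+\mathbb Z^k.\tag{4.2}$$

By Lemma 2.1(b), $\nabla v_\epsilon\to\nabla u$ locally uniformly in $B\setminus D$. So $w_\epsilon$ solves a linear divergence form equation whose coefficients converge locally uniformly there to $D\mathcal A(\nabla u)$. A subsequence converges locally uniformly to a bounded solution $w$ of
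$$\nabla\cdot(D\mathcal A(\nabla u)\nabla w)=0\quad\text{in }B\setminus D.$$
This equation is uniformly elliptic in $B$. Since $\mathcal H^{n-2}(D)<\infty$, the set $D$ has Newtonian capacity zero, and $w$ extends to a solution in $B$.

Let $c_*=\max_{\partial B'}w=\lim c_\epsilon$. Then $w\le c_*$ in $B'$ by the maximum principle, and in $B\setminus B'$ by (4.2). The strong maximum principle gives $w\equiv c_*$. At a point of $B$ where $u>m_0$, (4.2) forces $c_*=0$. Now (4.2) contradicts (4.1).

### 4.2. The case $k=n-1$

Write $g=\mathcal A_n$. For $u=Hf$, the flux $\int_Qg(\nabla u(x',h))\,dx'$ is independent of $h>0$. It tends to $0$ as $h\to\infty$, so it vanishes. If $g$ is linear, then $\int_Qu_{x_n}(x',h)\,dx'=0$, and hence $\mathcal E(f)=\int_Qf$.

Conversely, suppose this identity holds for all $f$. Applying it to $u(\cdot,h)$, we see that the mean of $u(\cdot,h)$ is constant. Thus, for every bounded periodic solution and every $h>0$,
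$$\int_Q\nabla u(x',h)\,dx'=0,\qquad\int_Qg(\nabla u(x',h))\,dx'=0.\tag{4.3}$$
We test (4.3) with small perturbations, in the spirit of Wolff's proof of [W, Lemma 1]. We use Lieberman's estimate [Li]: near a flat boundary, the Hölder norm of $\nabla u$ is locally controlled by $\sup|u|$ and the $C^2$ norm of the boundary values.

**Step 1.** *Every $\eta\in\mathbb R^n$ equals $\nabla Hf(0)$ for some smooth periodic $f$.*

Take $f=f_0+\lambda\psi$, where $\nabla f_0(0)=\eta'$, and $\psi\ge0$ is nonzero and vanishes near $0$. The number $\partial_nHf(0)$ is continuous in $\lambda$. After division by $|\lambda|$, it tends to $\partial_nH(\pm\psi)(0)$ as $\lambda\to\pm\infty$. These limits have opposite signs by Hopf's lemma. So $\partial_nHf(0)$ takes every real value.

**Step 2.** Fix $\xi\in\mathbb Z^k\setminus\{0\}$. For $\eta\neq0$, let $\zeta=(\xi,\tau)$ with $\operatorname{Im}\tau>0$ satisfy $\sum_{i,j}\partial_j\mathcal A_i(\eta)\zeta_i\zeta_j=0$. The matrix $\Sigma(\eta)=\operatorname{Re}(\zeta\otimes\bar\zeta)$ is continuous and positive semidefinite, with range $\Pi=\operatorname{span}(\xi,e_n)$. We claim that
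$$\operatorname{tr}(\Sigma(\eta)D^2g)=0\quad\text{in the viscosity sense on }\mathbb R^n\setminus\{0\}.\tag{4.4}$$

Since (4.3) also holds for $-g$, it suffices to exclude the following: for all small $\omega$,
$$g(\eta+\omega)\ge g(\eta)+\langle\lambda,\omega\rangle+\langle S\omega,\omega\rangle,\qquad\text{where }\operatorname{tr}(\Sigma(\eta)S)>0.\tag{4.5}$$

Take $u=Hf$ with $\nabla u(0)=\eta$. Given a small $\epsilon>0$, choose $r\le\epsilon$ with $|\nabla u-\eta|\le\epsilon^3$ on $B(0,10r)$. Let $\chi$ be a standard cutoff between $B(0,r)$ and $B(0,2r)$, extended periodically. For $\delta=1/N\le\epsilon r$, put
$$v=H\big(f+\epsilon\delta\chi\cos(2\pi\langle\xi,x'\rangle/\delta)\big),\qquad P=g(\nabla v)-g(\nabla u)-\langle\lambda,\nabla v-\nabla u\rangle.$$
Then $|v-u|\le\epsilon\delta$. By (4.3), $P$ has integral zero over $[-\frac12,\frac12]^k\times(0,\delta)$. On the part of this set where $|x'|\ge3r$, the boundary estimate gives $\nabla v\to\nabla u$ uniformly as $N\to\infty$. Fix $N$ so large that $|P|\le\epsilon^3r^k$ there.

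Cover $\{|x'|<3r\}$ by cubes $z+\delta Q$ with $z\in\delta\mathbb Z^k$. For each of them put
$$w(y)=\frac{(v-u)(z+\delta y)}{\epsilon\delta},\qquad|w|\le1.$$
Let $\epsilon\to0$, with any choice of $z$. The functions $(v(z+\delta y)-u(z))/\delta$ tend locally uniformly to $\langle\eta,y\rangle$, and their boundary values are locally bounded in $C^2$. So their gradients tend to $\eta$ locally uniformly on the closed half space.

Thus $w$ solves a linear equation whose coefficients tend to $D\mathcal A(\eta)$, and its boundary values are $\chi(z+\delta y')\cos(2\pi\langle\xi,y'\rangle)$. Caccioppoli's inequality and uniqueness of bounded solutions for the constant coefficient problem give
$$w-\chi(z)w_0\to0\quad\text{in }W^{1,2}(Q\times(0,1)),\qquad w_0=\operatorname{Re}e^{2\pi i\zeta\cdot y}.$$
The convergence is uniform in $z$, since $z$ was arbitrary.

The integral of $\nabla w_0\otimes\nabla w_0$ over $Q\times(0,1)$ is a positive multiple of $\Sigma(\eta)$. Also $\nabla v-\eta=\epsilon\nabla w+O(\epsilon^3)$ tends to $0$ uniformly on the cell. By (4.5), the average of $P$ over $(z+\delta Q)\times(0,\delta)$ is at least $\epsilon^2(a\chi(z)^2-o(1))$, for a fixed $a>0$. Summing, we find $\int P>0$ for small $\epsilon$. This contradiction proves (4.4).

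**Step 3.** Equation (4.4) also holds for the restriction of $g$ to each plane parallel to $\Pi$. To see this, penalize a strictly touching test function by a large multiple of the squared distance to the plane. The added Hessian is annihilated by $\Sigma$.

On $\Pi$ write $g=\rho^{p-1}G(\vartheta)$ in polar coordinates. As $G\in C^1$, (4.4) says that $G''$ equals a continuous function in the viscosity sense. So $G\in C^2$. Let $S$ now denote the $2\times2$ Hessian of $g|_\Pi$. At each point, (4.4) gives $S=0$ or $\det S<0$. Homogeneity gives
$$S\eta=(p-2)\nabla(g|_\Pi),$$
and ellipticity gives $\partial_ng>0$.

If $p\ne2$, then $\det S<0$ everywhere, so $\nabla(g|_\Pi)$ is an open map. But $\partial_\xi g/\partial_ng$ is homogeneous of degree $0$ and attains a maximum, which is impossible. Hence $p=2$. Then $S\eta=0$, so $S=0$ and $g|_\Pi$ is linear.

Varying $\xi$, we obtain $g(\eta)=g(\eta',0)+g(e_n)\eta_n$. On the planes parallel to $\Pi$, (4.4) now says that $g(\cdot,0)$ is affine on lines with direction $\xi$. By continuity it is affine on every line, so $g$ is linear. ∎

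## 5. Proof of Theorem C

We use Wolff's gap series with a fixed ratio, together with a large deviation estimate.

**Lemma 5.1.** *We have $d<k$ if and only if $\mathcal E(\phi)>\int_Q\phi$ for some $\phi\in\mathcal P$.*

*Proof.* If there is no such $\phi$, then $\mathcal E(f)\le c|f|_k$ on $\mathcal P_1$. So $\mu(k)=0$ and $d=k$.

Otherwise normalize $\phi$ so that $\int_Q\phi=0$, $|\phi|\le1$, and $\mathcal E(\phi)=4\lambda>0$. For a large integer $N$ put
$$S_m(x')=\sum_{j=0}^{m-1}\phi(N^jx').$$
Then $[S_m]_\gamma\le2[\phi]_\gamma N^{-\gamma}(N^m)^\gamma$. If $N$ is large enough, Lemma 2.4 applies for every $m$ with $\epsilon=\lambda$, $a=S_m$, $b=1$, and $N^m$ in place of $N$. It gives $\mathcal E(S_{m+1})\ge\mathcal E(S_m)+3\lambda$. So $\mathcal E(S_m)\ge3\lambda m$, and
$$f_m=(S_m/m-2\lambda)_+\in\mathcal P_1\quad\text{satisfies}\quad\mathcal E(f_m)\ge\lambda.$$

Let $\phi_N$ equal the average of $\phi$ on each lattice cube of side $1/N$. We may assume that $|\phi-\phi_N|\le\lambda$. The functions $\phi_N(N^jx')$, $0\le j<m$, are independent on $Q$, have mean zero, and are bounded by $1$. Their sum is constant on lattice cubes of side $N^{-m}$, and is at least $\lambda m$ where $f_m>0$.

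By Hoeffding's inequality, $Q\cap\operatorname{supp}f_m$ is covered by $cN^{km}e^{-\lambda^2m/2}$ such cubes. Thus $|f_m|_s\to0$ whenever $s>k-\lambda^2/(2\log N)$. Hence
$$d\le k-\frac{\lambda^2}{2\log N}.\qquad∎$$

The limit functional for $\tilde{\mathcal A}$ is $f\mapsto-\mathcal E(-f)$, and $\mathcal P$ is uniformly dense in the continuous periodic functions. So Theorem B and Lemma 5.1 give $\min(d,\tilde d)<k$, unless $k=n-1$ and $\mathcal A_n$ is linear. In that exceptional case they give $d=\tilde d=k$.

In case (ii), $d=\tilde d$ because $\mathcal A$ is odd. In case (i), $\Omega=-\Omega$, and the map $u(x)\mapsto u(-x)$ interchanges the solutions for $\mathcal A$ and $\tilde{\mathcal A}$. So again $d=\tilde d$. Theorem C now follows from Theorem A. ∎

## 6. Operators which are not odd

### 6.1. Proof of Theorem D

Put $\epsilon=p-2$ and assume $|\epsilon|\le1/2$. In this range the constants in the interior estimates are bounded in terms of $b$ and $n$, and $c$ now denotes such a constant. We have
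$$\mathcal A_n=q^\epsilon g,\qquad g(\eta)=(1+b^2)\eta_n+b\big(|\eta|+\eta_n^2/|\eta|\big).\tag{6.1}$$

Let $u$ be a nonconstant solution with $|u|\le1$. Let $\rho$ be the hyperbolic distance in $\mathbb R^n_+$. For a large $\Lambda=\Lambda(n)$ put
$$W(x)=\sup_y|\nabla u(y)|e^{-\Lambda\rho(x,y)},\qquad\zeta(x)=(1+|x|)^{-n-1}\frac t{t+\delta},\quad0<\delta<1.$$
Then $|\nabla u|\le W\le c/t$ and $|\nabla\log W|+|\nabla\log\zeta|\le c/t$. Also $\int\zeta/t<\infty$, and $\int|\nabla\zeta|\le c$ uniformly in $\delta$.

The gradient estimate, local boundedness, and Poincaré's inequality bound $|\nabla u(y)|$ by $c$ times its average on $B(y,t(y)/2)$. Hence
$$W(x)\le c\int|\nabla u(y)|e^{-\Lambda\rho(x,y)}t(y)^{-n}dy.$$
For large $\Lambda$, Fubini's theorem gives
$$\int\zeta W\le c\int\zeta|\nabla u|<\infty.\tag{6.2}$$

Test the equation with $t\zeta W^{-\epsilon}$. This is justified by cutoffs with gradient $O(1/t)$, because $|\mathcal A(\nabla u)|W^{-\epsilon}\le cW\le c/t$ and $\int\zeta/t<\infty$. We obtain
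$$\Big|\int\zeta\,\big(q(\nabla u)/W\big)^\epsilon g(\nabla u)\Big|\le c\int|\nabla\zeta|+c|\epsilon|\int\zeta W.$$
Since $s|s^\epsilon-1|\le c|\epsilon|$ for $0<s\le2$, the same bound holds for $|\int\zeta g(\nabla u)|$. Moreover $|\int\zeta u_{x_n}|\le\int|\nabla\zeta|$. So (6.1) and (6.2) yield
$$|b|\int\zeta|\nabla u|\le c+c|\epsilon|\int\zeta|\nabla u|.$$

For small $|\epsilon|$ we absorb the last term. Using (6.2) and letting $\delta\to0$, we get $\int(1+|x|)^{-n-1}W\,dx<\infty$. Thus $\int_0^1W(z,\tau)\,d\tau<\infty$ for almost every $z$. Finally, $|\nabla u(x',\tau)|\le c(a)W(z,\tau)$ when $|x'-z|\le a\tau$. Every such $z$ therefore lies in $\mathcal V(u)$. ∎

### 6.2. Final remarks

For an arbitrary operator in a half space, Theorem A and Lemma 5.1 give an exact criterion. A Fatou set of dimension less than $k$ exists if and only if $\mathcal E(\phi)-\int_Q\phi$ takes both signs on $\mathcal P$. For the operators of Theorem D it takes only one sign.

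Theorems A and C identify the optimal dimension potential theoretically. They do not give a closed formula for it in terms of $p$, $n$ and $k$, and I do not know one.
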